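\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\K{{\cal K}}
\def\D{{\cal D}}
\def\N{{\cal N}}
\def\E{{\cal E}}
\def\C{{\cal C}}
\def\G{{\cal G}}
\def\one{{\bf 1}}
\def\la{\langle}
\def\ra{\rangle}
\def\Om{\Omega}
\title{Condensation at All Densities in a Lattice Bose System with Hard-Core Interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
Hard-core bosons with $N$ levels per site and nearest neighbor hopping are
studied in $d\ge3$ dimensions. The ground state phase diagram is determined
rigorously for every finite $N\ge N_0(d)$. Between the empty phase and the Mott
insulator there is Bose-Einstein condensation at every chemical potential and
every density. No normal fluid occurs.
\end{abstract}

Mean-field theory predicts a condensate for lattice bosons over a wide range of
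densities. Here this prediction is proved for a model with hard-core
interaction. Each site $r$ of the torus $(\mathbb Z/L\mathbb Z)^d$, $L\ge3$,
carries $N$ levels. A pair $u=(r,i)$ of a site and a level is called a
{\it slot} and holds at most one boson. There are $V=L^d$ sites and $M=NV$
slots. We write $r(u)$ for the site of $u$, and $u\sim v$ if $r(u)$ and $r(v)$
are nearest neighbors. The Hamiltonian is
\begin{equation}
H=-\frac JN\sum_{u\sim v}a_u^\dagger a_v-\mu\sum_u a_u^\dagger a_u ,\qquad J>0,
\label{ham}
\end{equation}
where sums over $u\sim v$ run over ordered pairs. The density and the condensate
density per slot are
\begin{equation}
\rho=\frac1M\sum_u\la a_u^\dagger a_u\ra,\qquad
\rho_0=\frac1{M^2}\sum_{u\ne v}\la a_u^\dagger a_v\ra .
\end{equation}
On states which are symmetric in the levels of each site,
$A_r=\sum_ia_{(r,i)}$ is the lowering operator of a spin $N/2$, and (\ref{ham})
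is the XY model in a longitudinal field (cf.\ Ref.~\cite{mm}).

Ziegler \cite{zie} derived a zero temperature phase diagram of hard-core bosons
from the $N\to\infty$ saddle points of two discrete-time models, one with $N$
levels and one with $N$ colors. Besides the empty phase it contains a
superfluid, a gapped normal fluid and a Mott insulator. Eq.~(\ref{ham}) is a
Hamiltonian counterpart of his $N$ level model. Mean-field theory is known to
give the energy correctly for large spin \cite{lieb} or large coordination
number \cite{fpp}. This does not decide whether there is order when
$L\to\infty$ at fixed $N$.

For the model (\ref{ham}) such order was proved by reflection positivity at
$\mu=0$, i.e.\ at half filling \cite{dls,kls}. That method allows a staggered
potential \cite{alssy}, but not a uniform $\mu\ne0$. Other fillings have been
treated on the complete graph \cite{toth}, and an argument with permutation
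cycles, meant to include spin $1/2$ models, was announced in Ref.~\cite{suto}.
Recent preprints prove condensation of the dilute hard-sphere gas in the
continuum \cite{oai1}, magnetization of the isotropic ferromagnet \cite{oai2}
and order in the half-filled Hubbard model \cite{ms}. The following result
requires neither half filling nor a small density.

\begin{theorem}
Let $d\ge3$ and $x=|\mu|/(2dJ)$. There are constants $N_0,c,C>0$, depending only
on $d$, such that the following holds for $N\ge N_0$ and $L\ge3$.
\begin{itemize}
\item[(i)] For $x>1$ the unique ground state is the empty lattice if $\mu<0$ and
the full lattice if $\mu>0$. The gap is $|\mu|-2dJ$.
\item[(ii)] For $x<1$ every ground state satisfies
\begin{equation}
\rho_0\ge c\,(1-x)-1/M ,
\label{main}
\end{equation}
and the two lowest eigenvalues of $H$, counted with multiplicity, differ by at
most $CJ/[(1-x)M]$.
\item[(iii)] For fixed $\mu/J$ with $x<1$ and $N\to\infty$, the ground states
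have $\rho\to\frac12+\frac{\mu}{4dJ}$ and $\rho_0\to\frac14(1-x^2)$, uniformly
in $L$.
\item[(iv)] Let $L\to\infty$ at fixed $N$, and let $P/M$ tend to any number in
$(0,1)$. Then the lowest state with $P$ bosons has $\liminf\rho_0>0$.
\end{itemize}
\end{theorem}

The idea is to add a marked boson to the ground state and to ask whether the
mark can be located from the resulting configuration. If it cannot, there is a
condensate. Two independent guesses of the mark define a trial function with one
boson less. Its energy is bounded by terms in which the two guesses are close
to each other. In $d\ge3$ these terms are too weak to keep the guesses together.

From now on the unit of energy is fixed by $J=N$. Then the hopping amplitude is
1 and each slot has $D=2dN$ neighbors. The exchange
$a_u\leftrightarrow a_u^\dagger$ reverses $\mu$ and preserves $\rho_0$, so we
take $\mu\le0$ and put
\begin{equation}
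\nu=D-|\mu|=(1-x)D .
\end{equation}
The numbers of bosons and of empty slots at $r$ are $n_r$ and $h_r=N-n_r$.
Constants $c,C>0$ depend only on $d$ and may change from line to line, and $N$
is always sufficiently large in terms of $d$.\\

\noindent
a) {\it vacuum and full lattice}: Empty Phase and Mott Insulator (MI)

Let $\tau_{uv}$ exchange the contents of two slots. Then
\begin{equation}
H=H_0-\nu\sum_ua_u^\dagger a_u,\qquad
H_0=\frac12\sum_{u\sim v}\big(1-\tau_{uv}+2a_u^\dagger a_ua_v^\dagger a_v\big)\ge0 .
\label{h0}
\end{equation}
$H_0$ annihilates the vacuum and the constant one-boson state. For $\nu<0$ this
proves (i).

In the rest of the proof $\nu>0$. Let $E_0$ be the lowest eigenvalue of $H$ and
$K=H-E_0$. The inequality $K\ge0$ holds for {\it all} particle numbers, and this
will be essential. A vector is a function $\xi(T)$ of the set $T$ of occupied
slots, and
\begin{equation}
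(K\xi)(T)=c_{|T|}\,\xi(T)-\sum_{T\to T'}\xi(T'),\qquad c_j=|\mu|j-E_0 ,
\label{K}
\end{equation}
where $T\to T'$ runs over the hops of one boson to an empty neighboring slot. By
the Perron-Frobenius theorem the lowest state with a given particle number is
unique, strictly positive and symmetric in the levels. The observables $\rho$
and $\rho_0$ conserve the particle number. It is therefore enough to treat such
a state $\psi$ with $P$ bosons, $\|\psi\|=1$ and $K\psi=0$. We have $P\ge1$
because $\nu>0$. We may assume $P\le M/2$ because $P$ and $M-P$ bosons have the
same hopping energy.\\

\noindent
b) {\it two marks}: the Basic Inequality

For a set $S$ of $P+1$ slots and $u,v\in S$ define
\begin{equation}
R(S)^2=\sum_{u\in S}\psi(S-u)^2,\quad
\phi_S(u)=\frac{\psi(S-u)}{R(S)},\quad
\Theta_S(u,v)=R(S)\phi_S(u)\phi_S(v).
\end{equation}
$R>0$ and $\phi_S$ are a marginal and a conditional amplitude in the sense of
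Ref.~\cite{hunter}. We have $\sum_u\phi_S(u)^2=1$ and $\sum_SR(S)^2=M-P$. The
off-diagonal and the diagonal part of $\Theta$ are written as
\begin{align*}
f_{uv}(T)&=\Theta_{T+u+v}(u,v)&&(|T|=P-1,\ u\ne v),\\
g_u(T)&=\Theta_{T+u}(u,u)&&(|T|=P).
\end{align*}
Both are set to zero if a mark $u$ or $v$ lies in $T$. Norms include the sum
over the marks, so that $\|f\|^2+\|g\|^2=M-P$.

Let $A=\sum_ua_u$. H\"older's inequality gives
$(\sum_u\phi_S(u))^2\ge1/\sum_u\phi_S(u)^4$. Together with the Cauchy-Schwarz
inequality in $S$ this implies
\begin{equation}
M^2\rho_0+M-P=\|A^\dagger\psi\|^2
=\sum_SR(S)^2\Big(\sum_u\phi_S(u)\Big)^2\ge\frac{(M-P)^2}{\|g\|^2}.
\label{ipr}
\end{equation}
Thus an upper bound on $\|g\|$ is needed.

For a hop let $\tau$ be the transposition of its two slots. Let $k_u$ be the
number of bosons on the neighbors of $u$, and let $\sum'$ denote a sum over
unordered pairs $u\sim u'$ of slots that are neither in $T$ nor equal to the
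other mark. We introduce
\begin{align*}
\K_f&=c_{P-1}\|f\|^2-\sum_{T\to T'}\sum_{u\ne v}f_{uv}(T)f_{\tau u,\tau v}(T'),&
\K_g&=\sum_u\la g_u,Kg_u\ra,\\
\D_f&=\sum_{T,v}{\sum}'\big(f_{uv}(T)-f_{u'v}(T)\big)^2,&
\D_g&=\sum_T{\sum}'\big(g_u(T)-g_{u'}(T)\big)^2,\\
I&=\sum_S\sum_{u\sim v\ {\rm in}\ S}\Theta_S(u,u)\Theta_S(u,v),&
\N&=\sum_u\la g_u,k_ug_u\ra .
\end{align*}
All six quantities are nonnegative. For $\K_f$ this follows from the
Cauchy-Schwarz inequality, which gives $\K_f\ge\la\xi,K\xi\ra$ with
$\xi(T)=(\sum_{u\ne v}f_{uv}(T)^2)^{1/2}$.

\begin{lemma}\label{basic}
$\quad\K_f+2\D_f+\K_g+\D_g+\nu\|g\|^2\le\N+4I$.
\end{lemma}

\begin{proof}
Let $b_u$ be the number of neighbors of $u$ outside $S$. Abbreviate $R=R(S)$ and
$R'=R(S')$ for a hop $S\to S'$, and put
\[
o=\sum_{u\in S}\phi_S(u)\phi_{S'}(\tau u),\qquad
q=\sum_{u\in S}b_u\phi_S(u)^2-\sum_{u\sim w\ {\rm in}\ S}\phi_S(u)\phi_S(w).
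\]
Multiply $(K\psi)(S-u)=0$ by $\psi(S-u)$ and sum over $S$ and $u\in S$. A hop of
$S-u$ is either a hop of $S$ which leaves $u$ in place, or the hop of some
$w\in S$ into the slot $u$. The latter leads to $S-w$. Hence
\begin{equation}
\sum_SR^2(c_P+q)-\sum_{S\to S'}RR'\,o=0 .
\label{onemark}
\end{equation}
Here the terms of $o$ in which $u$ itself hops have been added and subtracted.
They have $S'-\tau u=S-u$, so they cancel the first sum in $q$.

Now use $c_{P-1}=2c_P-c_{P+1}$ and $o^2=2o-1+(1-o)^2$. By (\ref{onemark}),
\begin{equation}
Q:=\sum_SR^2(c_{P-1}+2q)-\sum_{S\to S'}RR'\,o^2
=-\la R,KR\ra-\sum_{S\to S'}RR'(1-o)^2\le0 .
\label{Q}
\end{equation}
Since $\phi_S$ is normalized, $Q$ is a quadratic form in $\Theta$:
\begin{align*}
Q=\sum_{S,u,v}(c_{P-1}+b_u+b_v)\Theta_S(u,v)^2
&-\sum_{S\to S'}\sum_{u,v}\Theta_S(u,v)\Theta_{S'}(\tau u,\tau v)\\
&-2\sum_{S,v}\sum_{u\sim w}\Theta_S(u,v)\Theta_S(w,v).
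\end{align*}
Its terms fall into four groups.
\begin{enumerate}
\item For $u\ne v$, the terms $b_u+b_v$ and the hops of $u$ or $v$ in the second
sum move a mark at fixed $T=S-u-v$. They give $2\D_f$.
\item For $u\ne v$, the other terms of the second sum are the hops of $T$ which
avoid the marks. The terms $u,w\ne v$ of the third sum are the hops of $T$ into
one of the two marks. Together with $c_{P-1}\|f\|^2$ they give $\K_f$.
\item The terms $u=v$ and $w=v$ of the third sum give $-4I$.
\item For $u=v$ in the first two sums, one term $b_u$ and the hops of $u$ give
$\D_g$. The rest is $\K_g+\nu\|g\|^2-\N$, because $c_{P-1}+b_u=c_P+\nu-k_u$.
\end{enumerate}
The lemma is therefore the inequality $Q\le0$.
\end{proof}

\noindent
c) {\it overfilled sites}: a Local Energy Bound

The right hand side of Lemma \ref{basic} must be controlled without knowing the
local state near the marks. For this purpose we derive operator inequalities.
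Let
\[
\theta=\tfrac58-\tfrac x4\in\big(\tfrac38,\tfrac58\big].
\]

\begin{lemma}\label{penalty}
For every set $\Gamma$ of sites and every site $r$,
\begin{align}
K&\ge\sum_{r'\in\Gamma}\big(cN^2\one_{\{n_{r'}\ge\theta N\}}-CN\big),\label{pen1}\\
K&\ge cN^2\one_{\{n_r\ge\theta N\}}-Cn_r .\label{pen2}
\end{align}
\end{lemma}

\begin{proof}
Replace a vector $\xi$ by the square root of the average of $|\xi|^2$ over all
permutations of levels. This preserves the distribution of the $n_r$ and, by
the Cauchy-Schwarz inequality, does not increase $\la\xi,K\xi\ra$. Thus it is
enough to consider spins ${\bf S}_r$ of size $N/2$, with $n_r=N/2+S_r^3$. Their
coherent states $|\Om\ra$, labeled by unit vectors $\Om=(\Om^\perp,\Om^3)$,
satisfy \cite{lieb}
\begin{equation}
\int|\Om\ra\la\Om|\,d\Om=1,\quad
\la\Om|{\bf S}|\Om\ra=\frac N2\Om,\quad
{\bf S}=\frac{N+2}2\int\Om\,|\Om\ra\la\Om|\,d\Om ,
\label{coh}
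\end{equation}
where $d\Om$ is uniform with total mass $N+1$. Up to a constant, the energy of a
product of coherent states is $N^2/2$ times
\[
e(\Om)=-\frac12\sum_{r\sim r'}\Om_r^\perp\cdot\Om_{r'}^\perp+2dx\sum_r\Om_r^3 .
\]
It depends on $\Om_r$ through $-B_r\cdot\Om_r$, with the local field
$B_r=(\sum_{r'\sim r}\Om_{r'}^\perp,-2dx)$ and $|B_r|\le4d$.

Fix $r$ and a neighbor $r'$. If $\Om_r^3\ge\frac18-\frac x2$, then $e$ can be
lowered by a constant by changing only $\Om_r$ and $\Om_{r'}$. There are two
cases.

For $|B_r|\ge1/(32d)$ we align $\Om_r$ with $\hat B_r=B_r/|B_r|$. Since
$\hat B_r^3\le-x/2$, this gains $|B_r|\,|\Om_r-\hat B_r|^2/2\ge|B_r|/128$.

For $|B_r|<1/(32d)$ we first replace $\Om_r$ by a horizontal unit vector
${\bf n}$ orthogonal to $\Om_{r'}$. This costs at most $1/(16d)$. The sign of
${\bf n}$ can be chosen such that the new field $B'$ at $r'$ obeys
${\bf n}\cdot B'\ge1$. Aligning $\Om_{r'}$ with $B'$ then gains at least
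$({\bf n}\cdot B')^2/(2|B'|)\ge1/(8d)$.

Call the new configuration $\tilde\Om$, and put $\tilde\Om=\Om$ if
$\Om^3_r<\frac18-\frac x2$. Let $U_r$ consist of $r$, $r'$ and all their
neighbors. With coherent states on $U_r$ only, the map
\[
\Phi_r(O)=\int|\Om\ra\la\Om|\otimes\la\tilde\Om|O|\tilde\Om\ra\,d\Om
\]
is completely positive and preserves the identity. It does not change terms of
$H$ outside $U_r$. By (\ref{coh}) it multiplies a bond leaving $U_r$ by
$N/(N+2)$, which is a change of norm at most $CN$. Applying (\ref{coh}) also to
the terms inside $U_r$ we find
\[
H-\Phi_r(H)\ge cN^2\int_{\Om_r^3\ge\frac18-\frac x2}|\Om_r\ra\la\Om_r|\,d\Om_r-CN .
\]
The integral is diagonal in $n_r$. Its eigenvalue is the probability that a beta
variable with parameters $n_r+1$ and $N-n_r+1$ exceeds $\theta-\frac1{16}$. This
variable has mean $(n_r+1)/(N+2)$ and variance at most $1/(4N)$. So the
eigenvalue is at least $1/2$ for $n_r\ge\theta N$.

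Suppose that no term of $H$ meets two of the sets $U_r$, $r\in\Gamma$. Then the
product $\Phi$ of the maps $\Phi_r$ gives
$K\ge K-\Phi(K)=\sum_{r\in\Gamma}(H-\Phi_r(H))$. Any $\Gamma$ splits into a
bounded number of such sets. Averaging over them proves (\ref{pen1}).

For (\ref{pen2}) take smooth functions $\chi_0,\chi_1$ of $n_r/N$ with
$\chi_0^2+\chi_1^2=1$, where $\chi_1=0$ below $1/4$ and $\chi_1=1$ above $3/8$.
The matrix $K-\chi_0K\chi_0-\chi_1K\chi_1$ has at most $2dN^2$ nonzero entries
per row, each of size $O(N^{-2})$. A row vanishes unless $n_r\ge N/4-1$.
Therefore $K\ge\chi_1K\chi_1-Cn_r$. Now insert (\ref{pen1}) for $\Gamma=\{r\}$
and use $N\chi_1^2\le4n_r$.
\end{proof}

Let $\omega_{uv}=2^{-{\rm dist}(r(u),r(v))}$, with the graph distance on the
torus. The weight of two distinct marks close to each other is
\begin{equation}
W=\sum_{u\ne v}\omega_{uv}\|f_{uv}\|^2 .
\end{equation}

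\begin{lemma}\label{contact}
$\quad\K_f+\D_f+\nu\|g\|^2\le CW$.
\end{lemma}

\begin{proof}
By level symmetry $g_u(T)$ has a common value $G_r$ on the empty slots of the
site $r$ (put $G_r=0$ if there is none). Moreover, $\phi_S(u)=\phi_S(v)$ for
$r(u)=r(v)$. Consequently
\[
\N=\sum_T\sum_{r\sim r'}h_rn_{r'}G_r^2,\qquad
\sum_T\sum_rh_rn_rG_r^2=\sum_{u\ne v,\ r(u)=r(v)}\|f_{uv}\|^2\le W .
\]
The terms of $\N$ with $n_{r'}\le n_r$ sum to at most $2dW$. By (\ref{pen2}),
applied to each $g_u$, those with $n_{r'}\ge\theta N$ sum to at most
$C(\K_g+\N)/N$.

It remains to treat $n_r<n_{r'}<\theta N$, which holds for at most one
orientation of each bond. Here $h_r\le\frac83h_{r'}$, and the definition of
$\theta$ gives $\frac54n_{r'}\le\frac\nu{4d}+\frac34h_{r'}$. Put
$p=\min\{\frac54n_{r'},\frac34h_{r'}\}$ and use
$G_r^2\le\frac43(G_r-G_{r'})^2+4G_{r'}^2$. Then
\begin{align*}
\tfrac54h_rn_{r'}G_r^2&\le\tfrac\nu{4d}h_rG_r^2+p\,h_rG_r^2\\
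&\le\tfrac\nu{4d}h_rG_r^2+h_rh_{r'}(G_r-G_{r'})^2+Ch_{r'}n_{r'}G_{r'}^2 .
\end{align*}
The three terms on the right sum to at most $\frac\nu2\|g\|^2$, $\D_g$ and $CW$.
For large $N$ we conclude that
\[
\tfrac98\N\le\K_g+\D_g+\tfrac\nu2\|g\|^2+CW .
\]
Finally, the Cauchy-Schwarz inequality gives
$4I\le4(2\N W)^{1/2}\le\frac18\N+64W$. Both estimates are inserted in Lemma
\ref{basic}.
\end{proof}

\noindent
d) {\it open sites}: a Resistance Bound

The form $\D_f$ describes a mark that moves through the empty slots of a fixed
configuration. We call a site {\it blocked} if $n_r\ge7N/8$ and {\it open}
otherwise. For a function $F$ on the open sites, $\E(F)$ is the sum of
$(F(r)-F(r'))^2$ over the bonds with two open ends.

Given a site $r$, extend the configuration periodically to $\mathbb Z^d$ with
$r$ at the origin, and let $\Lambda=\{0,\dots,L-1\}^d$. Let $|y|$ be the maximum
norm. Points with $|y-y'|=1$ are called $*$-adjacent. Let $\C(y)$ be the
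$*$-connected cluster of blocked points containing $y$; it is empty for open
$y$. The obstruction seen from $r$ is measured by
\begin{equation}
Y_r=\sum_{y\in\Lambda}\Big[(1+|y|)^{2-2d}+\frac1V\Big]s(y)^{2d},\qquad
s(y)=\min\{|\C(y)|,L\}.
\label{Y}
\end{equation}
The sum of the brackets is bounded uniformly in $L$. This is the only estimate
which needs $d\ge3$.

\begin{lemma}\label{resist}
If $Y_r\le4^{-d}$, then $r$ is open and there is a set $Z_r$ of at least
$(1-Y_r)V$ open sites with the following property. For every $F$ and every
$Z\subset Z_r$ with $|Z|\ge V/2$,
\[
\Big|F(r)-\frac1{|Z|}\sum_{z\in Z}F(z)\Big|\le C\,\E(F)^{1/2}.
\]
\end{lemma}

\begin{proof}
The term $1/V$ in (\ref{Y}) forces $s(y)<L$. Thus every cluster meeting
$\Lambda$ is finite, and $|\C(y)|=s(y)$. The {\it hull} of such a cluster is the
set of points which cannot be joined to infinity by a nearest neighbor path
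avoiding the cluster. It has at most $s(y)^d$ points, all within distance $s(y)$
of $y$. If it contained the origin, $y$ would contribute at least $4^{1-d}$ to
$Y_r$, which is excluded. Let $Z_r$ be the set of points of $\Lambda$ outside
all these hulls. Then $|Z_r|\ge V-\sum_ys(y)^d\ge(1-Y_r)V$.

We use the following theorem of Kesten \cite{kesten}. For a finite
$*$-connected set $\C\subset\mathbb Z^d$, the set $\partial\C$ of points which
are $*$-adjacent to $\C$ and lie outside its hull is connected by nearest
neighbor bonds. For a cluster, $\partial\C$ consists of open points.

For $z\in Z$ choose a lattice path $\gamma_z$ in $\Lambda$ from $0$ to $z$ within
a bounded distance of the straight segment. A point $y$ lies on at most
$CV(1+|y|)^{1-d}$ of these paths. If a path meets a cluster $\C$, the point
before its first visit and the point after its last visit belong to
$\partial\C$. The part between them can be replaced by a path in $\partial\C$.
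Repeating this for the remaining clusters produces an open path. Hence
\[
|F(0)-F(z)|\le\sum_{y\in\gamma_z}\sum_{b\in E(y)}|\nabla_bF| .
\]
Here $\nabla_bF$ is the difference across the bond $b$. The set $E(y)$ consists
of the bonds from $y$ to open neighbors if $y$ is open, and of the bonds in
$\partial\C(y)$ otherwise.

With $\sigma(y)=\max\{s(y),1\}$ we have $|E(y)|\le C\sigma(y)$. We also have
\[
\sum_{y\in\Lambda}\sigma(y)^{-1}\sum_{b\in E(y)}|\nabla_bF|^2\le C\E(F),
\]
since a bond touches only a bounded number of clusters, and all bonds used are
within distance $L$ of $\Lambda$. Averaging over $z$ and applying the
Cauchy-Schwarz inequality bounds the left hand side of the lemma by
\[
C\Big(\sum_{y\in\Lambda}(1+|y|)^{2-2d}\sigma(y)^2\Big)^{1/2}\E(F)^{1/2}.
\]
The last sum is at most $C+Y_r$.
\end{proof}

\begin{lemma}\label{rare}
$\quad\la\psi,Y_r\psi\ra\le Ce^{-cN}\quad$ and
$\quad\one_{\{Y_r>4^{-d}\}}\le Ce^{-cN}+CN^{-2}K$.
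\end{lemma}

\begin{proof}
We use exponential weights in the manner of Davies \cite{davies}. For a set
$\Gamma$ of sites and $0<\alpha\le1$ put
\[
\Xi=\alpha\sum_{r\in\Gamma}(n_r-\tfrac34N)_+,\qquad
m=\sum_{r\in\Gamma}\one_{\{n_r\ge5N/8\}} ,
\]
so that $\Xi\le\alpha Nm$. A hop changes $\Xi$ by at most $\alpha$, and at most
$2dN^2m$ hops of a given configuration change it at all. For $0\le t\le1$ let
$K_t$ be the Hermitian part of $e^{t\Xi}Ke^{-t\Xi}$. Since
$\cosh\alpha\le1+\alpha^2$, the row sums of $K-K_t$ show that
$K_t\ge K-2d\alpha^2N^2m$. By (\ref{pen1}) there is then an
$\alpha=\alpha(d)$ with $\Xi-K_t/N\le C|\Gamma|$. The vector
$\xi_t=e^{t\Xi}e^{-tK/N}\xi$ obeys
\[
\frac d{dt}\|\xi_t\|^2=2\la\xi_t,(\Xi-K_t/N)\xi_t\ra\le C|\Gamma|\,\|\xi_t\|^2 .
\]
If all of $\Gamma$ is blocked, $\Xi\ge\alpha N|\Gamma|/8$. With
$\kappa=\alpha/8$ and large $N$ this implies
\[
\|\one_{\{\Gamma\ {\rm blocked}\}}e^{-K/N}\|^2\le e^{-\kappa N|\Gamma|}.
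\]

Now $s(y)^{2d}\le\sum_\Gamma|\Gamma|^{2d}\one_{\{\Gamma\ {\rm blocked}\}}$, where
$\Gamma\ni y$ runs over the $*$-connected sets with at most $L$ points. There
are at most $C^j$ such sets of size $j$, and each projects one-to-one to the
torus. Summation gives
\[
\|Y_r^{1/2}e^{-K/N}\|^2\le Ce^{-\kappa N}.
\]
The first claim follows because $\psi=e^{-K/N}\psi$. For the second, write
$\xi=\xi'+\xi''$, where $\xi'$ is the spectral component with
$K\le\kappa N^2/4$. Then $\|Y_r^{1/2}\xi'\|^2\le Ce^{-\kappa N/2}\|\xi\|^2$ and
$\|\xi''\|^2\le CN^{-2}\la\xi,K\xi\ra$.
\end{proof}

\noindent
e) {\it order parameter}: Bose-Einstein Condensate (BEC)

Lemma \ref{rare} will be applied to the vectors $f_{uv}$. Their energy satisfies
\begin{equation}
\sum_{u\ne v}\omega_{uv}\la f_{uv},Kf_{uv}\ra\le\K_f+4DW .
\label{frozen}
\end{equation}
To see this, let $\Psi>0$ be the lowest state with $P-1$ bosons, and
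$K\Psi=\lambda\Psi$ with $\lambda\ge0$. For a hop put $t=\Psi(T')/\Psi(T)$, so
that $c_{P-1}=\lambda+\sum_{T'}t$ for each $T$. Then $\K_f$ equals
$\lambda\|f\|^2$ plus one nonnegative term
\[
\delta=tf^2-2ff'+f'^2/t
\]
for each unordered pair $\{(T,u,v),(T',\tau u,\tau v)\}$, where $f$ and $f'$ are
the two values of the function. If the hop avoids the marks, the pair
contributes $\omega\delta\le\delta$ to the left hand side of (\ref{frozen}).
Otherwise its two weights $\omega,\omega'$ differ by a factor of at most 2, and
it contributes
\[
\omega tf^2+\omega'f'^2/t\le\max\{\omega,\omega'\}(\delta+2ff')
\le\delta+2\omega f^2+2\omega'f'^2 .
\]
Each $(T,u,v)$ belongs to at most $2D$ pairs of this second kind. This proves
(\ref{frozen}).

We now split the sum over $T,u,v$ in $W$ according to the value of
$Y_{r(u)}(T)$. By Lemma \ref{rare} and (\ref{frozen}), the part with
$Y_{r(u)}>4^{-d}$ is at most $C(\K_f+W)/N$.

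For the other part fix $T$ and $v$. By level symmetry $f_{uv}(T)$ has a common
value $F(r)$ on the slots $u\notin T+v$ of a site $r$. An open site has between
$N/16$ and $N$ such slots. Therefore
\begin{equation}
\sum_{T,v}\E(F)\le\frac C{N^2}\D_f,\qquad
\sum_{T,v}\sum_{z\ {\rm open}}F(z)^2\le\frac CN\|f\|^2 .
\label{site}
\end{equation}
If $Y_r\le4^{-d}$, Lemma \ref{resist} gives
$F(r)^2\le C\E(F)+CV^{-1}\sum_{z\ {\rm open}}F(z)^2$. Since
$\sum_u\omega_{uv}\le CN$, the two parts together obey
\begin{equation}
W\le\frac CN(\K_f+\D_f+W)+\frac CV\|f\|^2 .
\label{close}
\end{equation}
By Lemma \ref{contact} the first term is at most $W/2$ for $N\ge N_0(d)$. Hence
\begin{equation}
\D_f+\nu\|g\|^2\le CW\le C\,\frac{M-P}V .
\label{final}
\end{equation}
Inserting this in (\ref{ipr}) we obtain
\[
\|A^\dagger\psi\|^2\ge c\,\nu V(M-P)\ge c\,(1-x)M^2 ,
\]
which proves (\ref{main}). The vector $A^\dagger\psi$ is orthogonal to $\psi$,
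and
\[
\la A^\dagger\psi,KA^\dagger\psi\ra\le\la\psi,[A,[H,A^\dagger]]\psi\ra\le CDM .
\]
The variational principle now gives the bound on the gap. This completes the
proof of (ii).\\

\noindent
f) {\it large $N$}: the Mean-Field Values

Fix $x<1$ and put $\bar\rho=(1-x)/2$. We have
$A_r^\dagger A_{r'}+A_{r'}^\dagger A_r\le A_r^\dagger A_r+A_{r'}^\dagger A_{r'}$,
and $A_r^\dagger A_r=n_r(N-n_r+1)$ on level-symmetric states. There
\[
H\ge2d\sum_r(n_r-\bar\rho N)^2-2d\bar\rho^2N^2V-2dNV .
\]
The product state with $\sqrt{1-\bar\rho}\,|0\ra+\sqrt{\bar\rho}\,|1\ra$ in each
slot has energy $-2d\bar\rho^2N^2V$. Thus
\begin{equation}
\frac1V\sum_r\la\psi,(n_r-\bar\rho N)^2\psi\ra\le N .
\label{conc}
\end{equation}
This gives $\rho\to\bar\rho$. It also gives
$\limsup\rho_0\le\bar\rho(1-\bar\rho)$, because
$\|A\psi\|^2\le V\sum_r\|A_r\psi\|^2$.

For the lower bound give the pair $(S,u)$ the probability $\psi(S-u)^2/(M-P)$,
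with expectation $\mathbb E$, and put $X=\bar\rho M\phi_S(u)^2$. Then
\[
\mathbb E\,X^{-1}=\frac{P+1}{\bar\rho M}\to1 .
\]
For small $\epsilon>0$ call a site {\it typical} if
$|n_r-\bar\rho N|\le\epsilon N$ in $S$. Let $\G$ be the event that $r=r(u)$ is
typical, that $Y_r\le\epsilon$, and that all but $\epsilon V$ sites are typical.
The probability of $(S-u,r)$ is at most $2\psi(S-u)^2/V$. So (\ref{conc}) and
Lemma \ref{rare} show that the probability of $\G$ tends to 1.

On $\G$ we write $\Theta_S(u,u)^2$ as the average of $f_{uv}(S-u-v)^2$ over the
$n_r-1$ other bosons $v$ at $r$. The configuration $T=S-u-v$ has the same
blocked sites as $S$. Apply Lemma \ref{resist} to the function $F$ of part e),
with $Z$ the set of typical sites in $Z_r$. This gives
\[
F(r)^2\le\frac{1+O(\epsilon)}V\sum_{z\in Z}F(z)^2+\frac C\epsilon\E(F).
\]
Here and below $O(\epsilon)$ may depend on $x$. All typical sites have the same
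number of empty slots up to a factor $1+O(\epsilon)$, and
$\bar\rho M/(n_r-1)=(1+O(\epsilon))V$. Summing over $T$, $v$ and $u$ with the
help of (\ref{site}) and (\ref{final}), we find
\[
\mathbb E[X\one_\G]
\le\frac{(1+O(\epsilon))\|f\|^2+CV\D_f/(\epsilon N)}{M-P}
\le1+O(\epsilon)+\frac C{\epsilon N}.
\]
Therefore $\limsup\mathbb E[(X+X^{-1}-2)\one_\G]=O(\epsilon)$. Since $\epsilon$
is arbitrary, $X\to1$ in probability. By the Cauchy-Schwarz inequality,
\[
\|A^\dagger\psi\|^2\ge\frac1{M-P}\Big(\sum_{S,u}R(S)^2\phi_S(u)\Big)^2
=(M-P)\bar\rho M\,\big(\mathbb E\,X^{-1/2}\big)^2 .
\]
Hence $\liminf\rho_0\ge\bar\rho(1-\bar\rho)=(1-x^2)/4$. None of these estimates
depends on $L$, and (iii) follows.\\

\noindent
g) {\it fixed particle number}: Condensation at Every Density

It remains to exclude that the grand canonical ensemble skips some densities.
Let $E(P)$ be the lowest energy of $P$ bosons at $\mu=0$. We show that $E(P)$ is
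convex.

A polynomial is called {\it stable} if it has no zero with all variables in the
open upper half plane. Two known facts are used. A linear map of multi-affine
polynomials in $z$ sends stable polynomials to stable ones or to zero, provided
its image of $\prod_u(z_u+w_u)$ is stable in $(z,w)$ \cite{bb}. A quadratic form
with nonnegative coefficients and exactly one positive eigenvalue is stable
\cite{cosw}.

Identify $\xi$ with $\sum_T\xi(T)\prod_{u\in T}z_u$. For $t>0$ the operator
$\exp[t(a_1^\dagger a_2+a_2^\dagger a_1)]$ maps $(z_1+w_1)(z_2+w_2)$ to
\[
z_1z_2+w_1w_2+(z_1w_2+z_2w_1)\cosh t+(z_1w_1+z_2w_2)\sinh t .
\]
The eigenvalues of this form are $\frac12(1\pm e^t)$ and
$\frac12(-1\pm e^{-t})$, so the operator preserves stability. By the Trotter
formula and Hurwitz's theorem, $e^{-tH}\prod_u(1+z_u)$ is stable at $\mu=0$.
Setting all $z_u$ equal gives a polynomial with real zeros and positive
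coefficients $p_P(t)$. Newton's inequalities imply $p_P^2\ge p_{P-1}p_{P+1}$.
Since $E(P)=-\lim_{t\to\infty}t^{-1}\log p_P(t)$, convexity follows.

By symmetry let $P\le M/2$. The lowest state with $P$ bosons is then a ground
state for $\mu=E(P)-E(P-1)\le0$. Convexity gives $\nu\ge(E(P)+DP)/P$, and
$E(P)+DP$ is the lowest eigenvalue of $H_0$ with $P$ bosons.

This eigenvalue is extensive. Indeed, let $P/M\to\rho_*>0$. Cover all but $o(V)$
sites by disjoint cubes of fixed side $\ell\ge2$ with $\rho_*N\ell^d\ge2$, and
drop from (\ref{h0}) all terms which are not inside a cube. In every
configuration a fraction of the cubes, bounded away from zero, holds two or more
bosons. Such a cube has strictly positive energy: a vector of zero energy would
have to be constant and to vanish whenever two bosons are neighbors. Thus $\nu$
stays away from zero as $L\to\infty$, and (iv) follows from (ii).\\

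\noindent
{\it Discussion}: When $\mu$ is raised at fixed $J$, a condensate appears at
$\mu=-2dJ$ and persists until the MI is reached at $\mu=2dJ$. The threshold
$N_0$ does not depend on $\mu$. Therefore the whole diagram is obtained for one
fixed model, including the regions near the two transitions where there is much
less than one boson or hole per site. There the condensate density grows at
least linearly with the distance from the transition. Collisions at high density
do not destroy the condensate, and a gapped normal fluid like that of
Ref.~\cite{zie} does not exist for (\ref{ham}) with $N\ge N_0$. The results are
collected in Table 1 and Fig.~1.

The use of two marks resembles the second moment method for directed polymers,
where transience also keeps two replicas apart \cite{poly}. The closest proof of
condensation is that of Ref.~\cite{oai1}. It bounds the second moment of a change
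of world lines averaged over random routes. Joint estimates for bad regions and
detours by Kesten's theorem appear there as well, and local spin measurements
and exponential weights are used in Ref.~\cite{ms}. The new step here is Lemma
\ref{basic}. It obtains the required cancellation from $K\ge0$ in the
neighboring particle number sectors, without world lines or an induction over
scales.

Lemma \ref{basic} holds for every $N$, but the later estimates need $N$ large,
and $N_0$ has not been computed. The case $N=1$ away from half filling is not
settled here. The theorem also makes no statement about $d=2$, positive
temperature, the superfluid stiffness or the discrete-time models of
Ref.~\cite{zie}.\\

\noindent
Table 1: The ground states for $d\ge3$, $N\ge N_0$ and $L\to\infty$, with
$x=|\mu|/(2dJ)$

\begin{center}
\begin{tabular}{c c c c}
\hline
phase: & Empty Phase & BEC & MI\\
\hline
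range: & $\mu<-2dJ$ & $|\mu|<2dJ$ & $\mu>2dJ$\\
gap: & $|\mu|-2dJ$ & 0 & $\mu-2dJ$\\
$\rho_0$: & 0 & $\ge c(1-x)$ & 0\\
$\rho_0$ for $N\to\infty$: & 0 & $(1-x^2)/4$ & 0\\
$\rho$ for $N\to\infty$: & 0 & $1/2+\mu/(4dJ)$ & 1\\
\hline
\end{tabular}
\end{center}

\begin{center}
\setlength{\unitlength}{1mm}
\begin{picture}(110,52)(0,-6)
\put(0,0){\vector(1,0){106}}
\put(0,0){\vector(0,1){42}}
\put(108,-1){$\mu$}
\put(-1,43){$J$}
\put(52,-4){\makebox(0,0){0}}
\thicklines
\put(52,0){\line(1,1){36}}
\put(52,0){\line(-1,1){36}}
\put(52,25){\makebox(0,0){BEC}}
\put(18,10){\makebox(0,0){EMPTY}}
\put(86,10){\makebox(0,0){MI}}
\put(18,39){\makebox(0,0){$\mu=-2dJ$}}
\put(88,39){\makebox(0,0){$\mu=2dJ$}}
\end{picture}
\end{center}
Fig.~1: Ground state phases of the Hamiltonian (\ref{ham}) for $d\ge3$ and
$N\ge N_0$. Both phase boundaries are exact.

\end{document}
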